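\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\polylog}{\mathop{\mathrm{polylog}}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\side}{\mathrm{side}}
\newcommand{\level}{\mathrm{level}}
\newcommand{\leng}{\mathrm{length}}
\newcommand{\piin}{\pi^{\mathrm{in}}}
\newcommand{\piout}{\pi^{\mathrm{out}}}
\newcommand{\sgin}{\sigma^{\mathrm{in}}}
\newcommand{\sgout}{\sigma^{\mathrm{out}}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}

\begin{document}

\title{Euclidean Steiner forest in $O(n\log n)$ time\\
with nearly optimal dependence on the accuracy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

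\begin{abstract}
We give a randomized approximation scheme for Steiner forest in $\R^d$ that
runs in $O(n\log n)$ time for every fixed dimension and accuracy. Given $n$
terminal pairs, it finds a $(1+\epsilon)$-approximation in time
$2^{\epsilon^{-1}\polylog(1/\epsilon)}\,n\log n$ in the plane and in time
$2^{O(\epsilon^{-d})}\,n\log n$ for $d\ge3$. Under the Satisfiability
Hypothesis of Stearns and Hunt, neither power of $1/\epsilon$ can be lowered.
For Steiner tree the power is $d-1$. In this sense the forest problem matches
the tree problem in the plane and is strictly harder in every higher dimension.
\end{abstract}

\section{Introduction}

\subsection{Results and background}

An instance of Euclidean Steiner forest consists of $n$ pairs of points of
$\R^d$. The points are called \emph{terminals}, and the two terminals of a pair
are \emph{mates}. A solution is a finite union of line segments that connects
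every terminal to its mate, and its total length is to be minimized. The
dimension $d$ is fixed throughout, and $0<\epsilon<1/4$. Our main results are
the following.

\begin{theorem}\label{thm:plane}
In the plane, a $(1+\epsilon)$-approximate Steiner forest can be found with
probability at least $1/2$ in time
$2^{\epsilon^{-1}\log^{O(1)}(1/\epsilon)}\,n\log n$.
\end{theorem}

\begin{theorem}\label{thm:general}
In $\R^d$, a $(1+\epsilon)$-approximate Steiner forest can be found with
probability at least $1/2$ in time $2^{O(\epsilon^{-d})}\,n\log n$.
\end{theorem}

Steiner forest has a 2-approximation in any metric~\cite{AKR95}. Borradaile,
Klein and Mathieu~\cite{BKM15} gave the first approximation scheme in the
plane, building on the work of Arora~\cite{Arora98} and
Mitchell~\cite{Mitchell99} on tours and trees. For fixed $\epsilon$ it takes
time $n(\log n)^{O(1/\epsilon)}$, with a constant factor exponential in
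$\epsilon^{-2}$.\footnote{The count of configurations in Lemma~3.2 of the arXiv
version of~\cite{BKM15} omits the choice of a subset of the
$\Theta(\epsilon^{-2})$ subsquares. This is harmless for their theorem, in
which $\epsilon$ is fixed.} Bateni and Hajiaghayi~\cite{BH12} simplified its
analysis. Chan, Hu and Jiang~\cite{CHJ18} found a scheme for doubling metrics,
and hence for $\R^d$. Bartal and Gottlieb~\cite{BG21} improved the time to
$n\,2^{(1/\epsilon)^{O(d^2)}(\log\log n)^2}$ with a deterministic algorithm.
Schemes for planar graphs are due to Bateni, Hajiaghayi and Marx~\cite{BHM11}
and to Eisenstat, Klein and Mathieu~\cite{EKM12}; the latter takes
$O(n\log^3n)$ time and is doubly exponential in $1/\epsilon$. We know of no
earlier $O(n\log n)$-time scheme for Euclidean Steiner forest, even in the
plane, and of no earlier $O(n\polylog n)$-time scheme for $d\ge3$.

Steiner tree is better understood. Rao and Smith~\cite{RS98} reached
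$O(n\log n)$ time, and Kisfaludi-Bak, Nederlof and W\k{e}grzycki~\cite{KNW25}
reached $2^{O(\epsilon^{1-d})}n\log n$. The factor $\log n$ is needed by
algebraic computation trees~\cite{DKS97}, but can be removed for tours and
trees if the floor function is available~\cite{MZ24}. One would hope to match
the bound of~\cite{KNW25} for forests. Theorem~\ref{thm:plane} does so up to a
polylogarithmic factor in the exponent. For $d\ge3$ we give evidence that this
is impossible.

Refutations of the Exponential Time Hypothesis have recently been announced
(see~\cite{Bartlmae26,Brunner26}). We therefore use the weaker
\emph{Satisfiability Hypothesis} of Stearns and Hunt~\cite{SH90}, in the
following form: for no $\alpha<1$ does 3SAT on $N$ clauses have a randomized
algorithm with running time $2^{O(N^\alpha)}$.

\begin{theorem}\label{thm:lower}
Let $d\ge3$ and $\alpha<1$. Under the Satisfiability Hypothesis, Steiner forest
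in $\R^d$ has no approximation scheme with running time
$2^{O(\epsilon^{-\alpha d})}n^{O(1)}$.
\end{theorem}

Under the same hypothesis, Bartlmae~\cite{Bartlmae26} ruled out time
$2^{O(\epsilon^{-\alpha(d-1)})}n^{O(1)}$ for Steiner tree, for all $d\ge2$ and
$\alpha<1$. His bound applies to forests and covers the plane. So the best
power of $1/\epsilon$ in the exponent is $1$ for $d=2$, and $d$ for $d\ge3$.

\subsection{Recursive dissection}

Arora's method cuts space by a randomly shifted quadtree. A near-optimal
solution crosses the boundary of each cell only a few times, at designated
\emph{portals}, and a dynamic program guesses these crossings. Each of the
$O(\log n)$ levels contributes an error, so each cell is given $\polylog n$
portals. This is the source of the polylogarithmic factor in~\cite{BKM15}.

Rao and Smith avoid this factor by using a spanner. We use no spanner. A cell
with $m$ terminals gets about $\polylog m$ portals, packed most densely near
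one chosen terminal. The errors of the levels then form a convergent series,
and the work in a cell is on average linear in $m$.

\subsection{Small dynamic programming table}

For forests, the table must also say which component contains each terminal
whose mate is outside the cell. The idea of~\cite{BKM15} is to divide the cell
into subcells of relative size $\epsilon$ and store one label per subcell. We
encode these labels with $O(1)$ bits per subcell, which gives
Theorem~\ref{thm:general}.

To see why the plane needs a further idea, picture $1/\epsilon$ long horizontal
components, with many terminals between them that may join either neighbour. A
vertical line can separate $\epsilon^{-2}$ independent choices, whereas a curve
that runs between two components separates almost none. We therefore let the
dynamic program guess curves that depend on the solution. Our main lemma
(Lemma~\ref{lem:cut}) finds a balanced curve with a short description. It slips
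between components that are far apart, and cuts through components only where
they are crowded enough to be merged cheaply. The proof combines low-diameter
partitions~\cite{Bartal96} with cycle separators~\cite{Miller86}.

Three other ideas are borrowed. Solution-dependent separators were used for
tours by Mitchell~\cite{Mitchell99}. Charging a merge to one of the two merged
components, and resolving labels by priority, goes back to~\cite{BHM11}.
Charging to the gaps between consecutive crossings of a line is
from~\cite{KNW25}.

\paragraph{Basic notation and definitions}
We work in the real RAM model. Logarithms are binary, and
$[r]=\{1,\dots,r\}$. The accuracy parameter $k$ is a power of two exceeding a
suitable constant. The notation $O(\cdot)$ hides factors depending on $d$, and
$\tO(\cdot)$ also hides powers of $\log k$. For partitions, $\pi\vee\pi'$ is
the finest common coarsening. A terminal in a set $X$ is \emph{active} if its
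mate is not in $X$.

\section{The algorithm}

We discretize the instance, dissect it at random, designate portals, and run
the dynamic program of Section~\ref{sec:dp}.

\subsection{Discretize}

Let $D>0$ be the largest distance between mates. Joining all mates by segments
gives the \emph{trivial solution}, so $D\le\OPT\le nD$. Sort the terminals
along each axis, and shrink every gap longer than $2nD$ between consecutive
coordinates to $2nD$. No connected set of length at most $nD$ spans such a gap.
Hence solutions of length at most $nD$ carry over between the two instances by
translating their components. If we end up with a longer solution, we output
the trivial one.

Now scale so that $D=nk^5$, and move each terminal to the nearest point of
$k^4\mathbb{Z}^d+(\frac12,\dots,\frac12)$. This changes the optimum by
$O(nk^4)=O(\OPT/k)$, and undoing it costs the same. From here on $\OPT$ refers
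to the rounded instance; note that $\OPT\ge n$. A \emph{site} is a point
occupied by terminals. We may assume that the sites lie in $(0,L)^d$, where
$L=O(n^3k^5)$ is a power of two. With binary search for the rounding, all this
takes $O(n\log L)$ time.

\subsection{Dissect}

Choose a shift $s\in\{0,\dots,L-1\}^d$ uniformly at random. The \emph{root
cell} is $[0,2L]^d-s$. Every cell of side greater than $1$ has $2^d$ children
of half the side. A cell is \emph{internal} if it contains at least two sites,
in which case its side exceeds $k^4$. The algorithm only visits internal cells
and their children. The centre of a cell $C$ is its \emph{anchor} $a(C)$, and
the \emph{anchor tree} joins each anchor to that of the parent cell.

A \emph{grid hyperplane} is an axis-parallel hyperplane at an integer
coordinate. Its \emph{level} is the side of the largest cell with a facet in
it. If $h$ meets $(0,L)^d$, then for every power of two $\nu\le L$,
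\begin{equation}\label{eq:prob}
\Pr[\level(h)\ge\nu]=1/\nu .
\end{equation}
The level of $h$ depends on one coordinate of $s$. Changing that coordinate so
that $h$ gets level $L$ yields another dissection, the \emph{$h$-dissection}.
It is independent of $\level(h)$. Within $(0,L)^d$, it has the same cells of
side at most $\level(h)$ as the true dissection.

\subsection{Designate portals}

Let $C$ be a cell other than the root, containing $n_C\ge1$ terminals, and put
$j_C=\lfloor\log n_C\rfloor+1$. Descend from $C$, always to the child with the
most terminals (breaking ties by a fixed rule), and let $z_C$ be the site
reached. Choose a set $\Pi_C\subset\partial C$ of \emph{portals} with
\[
\dist(x,\Pi_C)\le\frac{\|x-z_C\|}{k\,j_C^2}\qquad\text{for all }x\in\partial C .
\]
One regular grid for each facet and each dyadic range of $\|x-z_C\|$ is enough,
so
\[
|\Pi_C|=O\bigl((kj_C^2)^{d-1}u_C\bigr),\qquad
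u_C=\log\frac{2\,\side(C)}{\dist(z_C,\partial C)} .
\]
The root has no portals. The set $P_Q$ of \emph{candidate points} of an
internal cell $Q$ consists of $\Pi_Q$ and the anchors of all cells in $Q$ of
side at least $\side(Q)/k^3$.

\begin{lemma}\label{lem:accuracy}
Let $C_1,C_2,\dots$ be cells that contain terminals and have $x$ on their
boundaries, each a child of the next. Then
$\sum_i\dist(x,\Pi_{C_i})/\side(C_i)=O(1/k)$.
\end{lemma}

\begin{proof}
The cells with a given value $j$ of $j_{C_i}$ are consecutive, and each holds
more than half of the terminals of the next. So they share the same site $z$,
which lies in the smallest of them, say $C$. Then $\|x-z\|\le\sqrt d\,\side(C)$,
and these cells contribute at most $2\sqrt d/(kj^2)$ in total. Sum over $j$.
\end{proof}

\begin{lemma}\label{lem:moments}
For $c\ge1$ we have $\E\sum_C|\Pi_C|^c\le(ck)^{O(c)}\,n\log L$, where $C$
ranges over the cells that contain terminals.
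\end{lemma}

\begin{proof}
We have $|\Pi_C|^c\le k^{O(c)}(j_C^{4dc}+u_C^{2c})$. Consider the cells of one
side $\ell\le L$. Since $j_C^{4dc}\le(2c)^{O(c)}2^{j_C}\le(2c)^{O(c)}n_C$, the
first terms sum to $(2c)^{O(c)}n$. For a terminal $t$ in the cell $C$, let
$u(t)=\log(2\ell/\dist(t,\partial C))$. Then $\sum_Cu_C^{2c}\le\sum_tu(t)^{2c}$.
The terminal is at the centre of a uniformly random unit cell of $C$, so
$\Pr[u(t)\ge i]=O(2^{-i})$ and $\E\,u(t)^{2c}\le(2c)^{O(c)}$.
\end{proof}

\section{The Dynamic Program}\label{sec:dp}

\subsection{The dynamic programming algorithm}

\subsubsection*{Labellings}

Fix an integer $r$. A \emph{labelling} $\phi$ of a cell $Q$ selects a set
$X(\phi)$ of terminals in $Q$ and maps its active terminals to $[r]$. For an
internal cell $Q$ of side $\ell$ we allow one of two families of labellings.

\begin{description}
\item[Pointer labellings] (any $d$, with $r=2dk^{d-1}+1$). Here $X(\phi)$ is
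the set of all terminals in $Q$. Divide $Q$ into subcells of side $\ell/k$. A
\emph{pointer map} stores in each subcell either a pointer to a subcell sharing
a facet with it or, if the subcell touches $\partial Q$, possibly an element of
$[r]$ instead. A labelling has one pointer map for each facet of $Q$. An active
terminal takes the first facet whose hyperplane separates it from its mate, and
follows the pointers of that map from its own subcell to a label. If the
pointers cycle, the label is $1$. There are
$2^{O(k^d)}r^{O(k^{d-1})}=2^{O(k^d)}$ pointer labellings.

\item[Program labellings] ($d=2$, with $r=k\log^{c}k$ for a large constant
$c$). Let $Q^+$ be the ancestor of $Q$ of side $k\ell$, or the root if there is
no such ancestor. A \emph{program} is a directed acyclic graph with a start
node and at most $r$ nodes. Given a terminal $t$ of $Q$, each non-sink node
asks whether $t$, or its mate, lies in a set $Z$, and branches on the answer.
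Here $Z$ is a cell in $Q^+$ of side at least $\ell/k^3$, or a half-plane bounded
by a side of $Q^+$. Each sink either rejects $t$, or puts it in $X(\phi)$ and
names its label. There are $(kr)^{O(r)}=2^{\tO(k)}$ programs.
\end{description}

A cell with a single site has one labelling, which selects all its terminals
and uses only the label $1$. Its only candidate point is the site.

\subsubsection*{Indices of the table: configurations}

A \emph{configuration} of $Q$ is a tuple $(\phi,b,\piin,\piout)$, where $\phi$
is an allowed labelling, $b=(b_1,\dots,b_r)$ is a list of candidate points, and
$\piin,\piout$ are partitions of $[r]$. A union of segments \emph{realizes} it
if the following hold.
\begin{itemize}
\item It connects $b_i$ and $b_j$ whenever $i$ and $j$ are equivalent in
$\piin$.
\item After $b_i$ is glued to $b_j$ for all $i,j$ equivalent in $\piout$, it
connects all mates within $X(\phi)$, and connects each active terminal $t$ to
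$b_{\phi(t)}$.
\end{itemize}

\subsubsection*{Consistent steps}

A \emph{step} at an internal cell $Q$ consists of a parent configuration of $Q$
(subscript $0$), at most $2^d+2$ child configurations (subscripts $i\ge1$), and
a partition $\theta$. Each child configuration belongs to $Q$ or to a child of
$Q$. The ground set of $\theta$ is the disjoint union of the copies of $[r]$
belonging to all these configurations. Put
\[
\sgin=\theta\vee\bigvee_{i\ge1}\piin_i,\qquad \sgout=\sgin\vee\piout_0 .
\]
The step is \emph{consistent} if the sets $X(\phi_i)$, $i\ge1$, partition
$X(\phi_0)$ and the following hold.
\begin{enumerate}
\item (\emph{internal}) Indices equivalent in $\piin_0$ are equivalent in
$\sgin$.
\item (\emph{external}) Indices equivalent in some $\piout_i$ are equivalent in
$\sgout$.
\item (\emph{terminal}) Let $t$ be active in $X(\phi_i)$, $i\ge1$. If its mate
$t'$ lies in $X(\phi_j)$, $j\ge1$, then $\phi_i(t)$ and $\phi_j(t')$ are
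equivalent in $\sgout$. Otherwise $\phi_i(t)$ and $\phi_0(t)$ are equivalent in
$\sgout$.
\end{enumerate}
The \emph{cost} of the step is the total length of $(1+1/k)$-approximate
Steiner trees, one on the points of each part of $\theta$. Such a tree is found
in time $2^{O(r)}$ by the Dreyfus--Wagner algorithm~\cite{DW71}, with Steiner
points taken from a grid of $O(kr)^d$ points in the smallest axis-parallel cube
containing the part.

\subsubsection*{Dynamic programming procedure}

Configurations of single-site cells have value $0$, and all others start at
$\infty$. Process the internal cells bottom-up, making $k$ passes over the
consistent steps at each. A step replaces the value of its parent configuration
by its own cost plus the values of its child configurations, if that is
smaller. The \emph{answer} is the least value of a root configuration that
selects all terminals and whose $\piout$ consists of singletons.

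\subsubsection*{Conforming solutions}

Let $H$ be a graph drawn with straight edges, in which every site is a vertex
with a loop of length zero, and mates are connected. A \emph{piece} $v$
consists of a cell $Q_v$ and a set $H_v$ of edges. Let $X_v$ be the set of
terminals whose loops are in $H_v$. Let $\partial v$ be the set of vertices
incident both to an edge in $H_v$ and to an edge outside it. A
\emph{conforming solution} is such a graph with a rooted tree of pieces that
has the following properties.
\begin{itemize}
\item (\emph{nesting property}) The root consists of the root cell and all of
$H$. A leaf consists of a single-site cell and the loop at its site. Any other
piece $v$ has an internal cell and at most $2^d+2$ children. Their edge sets
are disjoint subsets of $H_v$ that together contain its loops, and their cells
are $Q_v$ or children of $Q_v$. At most $k$ pieces on a root-to-leaf path have
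the same cell.
\item (\emph{boundary property}) $|\partial v|\le r$.
\item (\emph{label property}) For some numbering of $\partial v$, an allowed
labelling of $Q_v$ selects $X_v$ and maps each active terminal to a vertex of
$\partial v$ in its own component of $H$.
\end{itemize}
Its \emph{displacement} is $\sum_v\sum_{x\in\partial v}\dist(x,P_{Q_v})$, and
its \emph{cost} is $\leng(H)$ plus twice the displacement. The component of an
active terminal always contains a vertex of $\partial v$. So, for the label
property, it suffices that the labelling can identify this component.

\begin{theorem}[Structure Theorem]\label{thm:structure}
For each shift there is a conforming solution, such that the expected cost is
at most
\begin{enumerate}[(a)]
\item $(1+O(1/k))\,\OPT$ with pointer labellings, in any dimension;
\item $(1+\tO(1/k))\,\OPT$ with program labellings, in the plane.
\end{enumerate}
\end{theorem}

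\begin{theorem}\label{thm:correct}
The dynamic program yields a feasible solution of length at most its answer.
The answer is at most $1+1/k$ times the cost of any conforming solution.
\end{theorem}

\subsection{Running time}\label{sec:time}

Let $K$ bound the number of choices of cells, labellings and partitions in a
step. Then $K=2^{O(k^d)}$ for pointer labellings, and $K=2^{\tO(k)}$ for program
labellings. Consistency does not depend on the lists $b$, so at a cell $Q$ it
is tested for all choices in time $Kk^{O(1)}n_Q$. The numbers $n_Q$ sum to
$O(n\log L)$. The lists of a step comprise $O(r)$ candidate points of $Q$ and
its children. By Lemma~\ref{lem:moments}, the expected number of choices of
lists, summed over all $Q$, is $(rk)^{O(r)}n\log L$. As $\log L=O(\log nk)$,
the expected running times are $2^{O(k^d)}n\log n$ and $2^{\tO(k)}n\log n$.

\subsection{Correctness (proof of Theorem~\ref{thm:correct})}

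\paragraph{Soundness}
We show that a configuration of finite value has a realization no longer than
its value. For a single-site cell the site alone is one. For a consistent step,
take the union of the realizations of the children and the trees for $\theta$.
It connects points equivalent in $\sgin$, which suffices for $\piin_0$. After
gluing by $\piout_0$ it connects points equivalent in $\sgout$, so gluing by
any $\piout_i$ adds no new connections. The terminal condition supplies the
remaining requirements. A realization of the final root configuration is a
feasible solution.

\paragraph{Completeness}
Give each piece $v$ of a conforming solution the following configuration. The
labelling is the one from the label property. The list consists of the
candidate points nearest to the vertices of $\partial v$, padded with dummy
entries that are singletons in all partitions. The partitions $\piin$ and
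$\piout$ record connectivity in $H_v$ and in $H$. For the step at $v$, let
$\theta$ record connectivity in the set $E_v$ of edges of $H_v$ that belong to
no child; in particular, entries for the same vertex are equivalent.

A path can enter or leave the edge set of a piece only at a boundary vertex of
that piece. Hence $\sgin$ is connectivity in $H_v$, $\sgout$ is connectivity in
$H$, and the step is consistent. Its cost is at most $1+1/k$ times the sum of
$\leng(E_v)$ and the distances by which its entries were moved. The sets $E_v$
are disjoint, and each entry occurs in at most two steps. By the nesting
property, the $k$ passes perform these steps in a suitable order. \qed

\section{Proof of the Structure Theorem, part (a)}\label{sec:general}

Fix an optimal forest $F\subset(0,L)^d$, independently of the shift. It has
$O(n)$ segments. After bending them slightly, we may assume that
$\leng(F)\le\OPT+1$, that no vertex is on a grid hyperplane, and that no point
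of $F$ is on two of them. A \emph{crossing} is a point of $F$ on a grid
hyperplane. There are $O(\OPT+n)=O(\OPT)$ crossings. Subdivide $F$ at each
crossing $x$ and at two points $x^-,x^+$ just on either side of it. Unless we
say otherwise, \emph{component} means a component of $F$.

We start with $H=F$, plus the loops, and use two operations.
\begin{itemize}
\item To \emph{attach} a non-crossing vertex to the anchor of a cell $C$
containing it, add the edge to the anchor of its unit cell, and the path in the
anchor tree from there to $a(C)$. This costs $O(\side(C))$. More generally we
may add any edges of the anchor tree.
\item To \emph{cancel} a crossing $x$, delete $x$ and its two edges. We do this
only if $x^-$ and $x^+$ stay connected.
\end{itemize}
So connections between non-crossing vertices are never lost, and $H$ stays
feasible. We say that components are \emph{joined} if their non-crossing
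vertices are all connected in $H$.

An edge of the anchor tree is \emph{owned} by the parent cell, and every other
edge by the unit cell containing it. A pair $(Q,R)$, where $R\subseteq Q$ is a
union of unit cells, defines the piece with cell $Q$ whose edges are those with
owner contained in $R$. Inspecting the edges at each vertex shows:
\begin{equation}\label{eq:bdry}
\parbox{0.85\textwidth}{every boundary vertex of the piece is a surviving
crossing on $\partial R$ or the anchor of a maximal cell contained in $R$.}
\end{equation}
We obtain trees of pieces by recursively partitioning $R$. Pairs without
terminals are discarded, and a pair whose cell has a single site is replaced by
the corresponding leaf. In this section the pairs are simply $(Q,Q)$.

\subsection{Linking}

An \emph{object} is a set of non-crossing vertices of $F$ that are connected in
$H$. It \emph{meets} a cell if one of its vertices lies in the cell.

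\begin{lemma}\label{lem:link}
Let $\mathcal O$ be a finite family of objects.
\begin{enumerate}[(a)]
\item Suppose each object has a budget. By attachments of total length $O(1)$
times the sum of the budgets, we can connect any two objects that meet a common
cell whose side is at most both their budgets.
\item Suppose $\mathcal O$ and a grid hyperplane $h$ are independent of the
shift. By attachments of expected total length $O(|\mathcal O|/k)$, we can
connect any two objects that meet a common cell of side at most $\level(h)/k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Start with each object in its own class, and go through the cells in order
of increasing side. While a cell of side $\nu$ meets two objects of budget at
least $\nu$ in different classes, attach both to its anchor and unite the
classes. The \emph{leader} of a class is its object of largest budget, with
ties broken by a fixed order. Charge the cost $O(\nu)$ to the leader that loses
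its status. Its budget is at least $\nu$, and it is never charged again.

(b) Simulate this process in the $h$-dissection with infinite budgets. It makes
fewer than $|\mathcal O|$ unions, none of which depends on $\level(h)$. Carry
out those in cells of side $\nu\le\level(h)/k$, which are true cells.
By~\eqref{eq:prob}, each union has expected cost $O(\nu)/(k\nu)$.
\end{proof}

\subsection{The boundary property}\label{sec:patch}

For each grid hyperplane $h$, apply Lemma~\ref{lem:link}(b) to the single
vertices $x^-$ with $x$ a crossing on $h$, and again to the vertices $x^+$.
Then, in every facet within $h$ of a cell of side $\level(h)/k$, cancel all
crossings but one. The expected added length is $O(\OPT/k)$. Each facet of an
internal cell now has at most $k^{d-1}$ surviving crossings.
By~\eqref{eq:bdry}, $|\partial v|\le2dk^{d-1}+1$.

\subsection{The displacement}\label{sec:disp}

Anchors and sites on the boundaries of pieces are candidate points, so only
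crossings are displaced. Fix a crossing $x$ on $h$. A true cell with $x$ on its
boundary is a cell $C$ of the $h$-dissection with $\side(C)\le\level(h)$. The
cells of the $h$-dissection that have $x$ on their boundary and contain
terminals form two chains, one on each side of $h$. These chains and their
portals are independent of $\level(h)$. By~\eqref{eq:prob} and
Lemma~\ref{lem:accuracy}, the expected total displacement of $x$ is at most
\[
\E\sum_C\frac{\dist(x,\Pi_C)}{\side(C)}=O(1/k).
\]
The sum over all crossings is $O(\OPT/k)$.

\subsection{The label property}

For each $h$, apply Lemma~\ref{lem:link}(b) to the components that cross $h$.
This adds expected length $O(\OPT/k)$ and gives a version of the cell property
of~\cite{BKM15}:
\begin{equation}\label{eq:cell}
\parbox{0.85\textwidth}{components that cross $h$ and meet a common cell of
side at most $\level(h)/k$ are joined.}
\end{equation}
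Let $Q$ be internal and let $h$ contain a facet of $Q$. Consider the components
that contain an active terminal of $Q$ and cross $h$. By~\eqref{eq:cell}, those
meeting a given subcell of $Q$ lie in a single component of $H$; colour the
subcell by it. Each of them leaves $Q$. So from every coloured subcell, a
sequence of facet-adjacent subcells of the same colour leads to a subcell
touching $\partial Q$. Pointers along shortest such sequences form a pointer
map that identifies the colour. If $h$ separates a terminal of $Q$ from its
mate, then its component crosses $h$, and this map labels it correctly. This
proves part~(a).

\section{Proof of the Structure Theorem, part (b)}\label{sec:plane}

Now $d=2$. We keep the graph $H$ of Section~\ref{sec:general}, add to it, and
choose new pieces. First apply Lemma~\ref{lem:link}(a) to the components, each
with budget $1/k$ times its diameter. At cost $O(\OPT/k)$ this ensures, for all
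$\lambda$:
\begin{equation}\label{eq:premerge}
\parbox{0.85\textwidth}{components of diameter at least $k\lambda$ that meet a
common cell of side $\lambda$ are joined.}
\end{equation}

\subsection{Regions and their mass}

Let $Q$ be an internal cell of side $\ell$, and put $\lambda=\ell/k^3\ge k$.
The cells of side $\lambda$ in $Q$ are \emph{fine cells}, their sides are
\emph{fine edges}, and a \emph{region} is a union of fine cells. A partition
\emph{splits} a cell that lies in no single part. A region splits a cell if the
interior of the cell meets both the region and its complement.

A \emph{port} is a pair $(c,e)$, where $c$ is a fine cell and $e$ is a side of
$c$ containing a crossing of $F$, cancelled or not. Its weight is
$w(h)=\min\{\ell,\level(h)\}$, where $h$ is the line through $e$. The
\emph{mass} $M(R)$ of a region $R$ is the total weight of the ports with
$c\subseteq R$. Mass is additive, and $M(Q)\le4k^6\ell$.

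A cell $C\subseteq Q$ is \emph{$R$-crossed} if some port has
$c\subseteq C\cap R$ and $e\subseteq\partial C$. Such a port has weight at
least $\side(C)$, and it serves at most one cell of each size. Hence
\begin{equation}\label{eq:crossed}
\sum_{C\text{ is }R\text{-crossed}}\side(C)\le2M(R).
\end{equation}
A region is \emph{heavy} if $M(R)>\Lambda\ell$, where $\Lambda=c_0\log k$ for a
large constant $c_0$.

\begin{lemma}\label{lem:mass}
The expected total mass of the heavy internal cells is $\tO(\OPT)$.
\end{lemma}

\begin{proof}
A \emph{gap} is an interval between consecutive crossings on a grid line. There
are $O(\OPT)$ gaps. For a line $h$ containing fine edges of $Q$, let $g_Q(h)$
count the gaps on $h$ that lie in $Q$ and contain an endpoint of a fine edge.
Then $M(Q)\le2\sum_hw(h)(1+g_Q(h))$. Also $\sum_hw(h)=O(\ell\log k)$, since the
lines of each level contribute $O(\ell)$. For large $c_0$, a heavy $Q$
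therefore has $M(Q)\le4\sum_hw(h)g_Q(h)$.

Fix a gap of length $y$ on $h$, and a side $\ell\ge\max\{y,1\}$. The gap lies
in at most two cells of this side. It is counted only if $\level(h)\ge\lambda$,
and $\E[w(h)\mathbf 1_{\level(h)\ge\lambda}]=O(\log k)$ by~\eqref{eq:prob}.
Independently of $\level(h)$, it contains an endpoint of a fine edge with
probability at most $\min\{1,(y+1)k^3/\ell\}$. These probabilities sum to
$O(\log k)$ over $\ell$. So each gap contributes $O(\log^2k)$.
\end{proof}

The next lemma is proved in Section~\ref{sec:cut}. Relative to $Q$, a component
is \emph{large} if its diameter is at least $k\lambda$, and \emph{small}
otherwise.

\begin{lemma}[Cut Lemma]\label{lem:cut}
Let $R$ be a heavy region of $Q$, of mass $M$. Let $\mu$ be the largest power
of two not exceeding $\min\{M/k^2,\ell/2\}$, so that $\mu\ge k\lambda$. There
are a partition of $Q$ into six regions $A_1,A_2,S_1,\dots,S_4$ and a set of
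$\tO(k)$ \emph{seams}, each a side of a cell and of length between $\lambda$
and $\mu$, such that:
\begin{enumerate}[(i)]
\item $M(A_i\cap R)\le\frac23M$, and each $S_i$ lies in one child of $Q$;
\item the partition splits $\tO(k)$ cells;
\item every crossing between two fine cells of $R$ in different parts is on a
seam.
\end{enumerate}
Moreover, by adding length $\tO(M/k)$ to $H$ and cancelling crossings, we can
ensure that:
\begin{enumerate}[(i)]\setcounter{enumi}{3}
\item at most one crossing survives on each seam, and the components crossing
any one seam are joined;
\item the large components that lie in $R$, but in no single part, fall into
$\tO(1)$ sets of joined components.
\end{enumerate}
\end{lemma}

We define a tree of pairs $(Q,R)$, called \emph{nodes}, starting with $Q$ and
$R$ both equal to the root cell. If $R$ is heavy and lies in no child of $Q$,
we make an \emph{adaptive cut}. That is, we apply Lemma~\ref{lem:cut}, and the
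children are the pairs $(Q,R\cap Y)$ for the six parts $Y$. Otherwise we make a
\emph{midline cut}, whose children are the pairs $(Q',R\cap Q')$ for the
children $Q'$ of $Q$.

By (i), a root-to-leaf path has $O(\log k)$ nodes with the same cell. This
gives the nesting property. It also shows that each fine cell of $Q$ lies in
$O(\log k)$ regions cut at $Q$. By Lemma~\ref{lem:mass},
\begin{equation}\label{eq:total}
\E\sum_{\text{adaptive nodes }(Q,R)}M(R)=\tO(\OPT).
\end{equation}
We can therefore afford to spend $\tO(M(R)/k)$ at every adaptive node.

\subsection{The boundary property and the displacement}

The \emph{window} of a node $v=(Q,R)$ consists of $v$ and its ancestors whose
cells have side at most $k^4\ell$. It has $\tO(1)$ nodes. The parts of an
earlier cut are unions of cells larger than $Q^+$. So $Q^+$ lies in the region
of the first node of the window, and $R$ is obtained from $Q$ by intersecting
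with one part of each later cut on the path to $v$. By (ii),
\begin{equation}\label{eq:split}
R\text{ splits }\tO(k)\text{ cells contained in }Q .
\end{equation}
Hence $R$ contains $\tO(k)$ maximal cells, and their anchors are candidate
points. At most $4k$ crossings survive on $\partial Q$. Any other crossing on
$\partial R$ had its two sides separated by an adaptive cut in the window, so
it is on a seam of that cut by (iii). By (iv) and~\eqref{eq:bdry},
$|\partial v|=\tO(k)$.

For each cell, a crossing on its boundary belongs to $O(\log k)$ pieces with
that cell. As in Section~\ref{sec:disp}, these contribute expected displacement
$\tO(\OPT/k)$. Now consider the surviving crossing on a seam of an adaptive
node $u$ with fine side $\lambda$. It is a boundary vertex of $\tO(1)$ pieces
that have $u$ in their window, and each time it is within $\lambda$ of the
anchor of a fine cell. Over all seams of $u$ this gives $\tO(k\lambda)$, which
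we can afford.

\subsection{The label property}

A terminal is \emph{separated} at a node $(Q,R)$ if it and its mate lie in $R$
but in different parts of the cut made there.

\begin{lemma}\label{lem:rule}
After adding expected length $\tO(\OPT/k)$ to $H$, every node $u=(Q,R)$ has a
program of size $\tO(k)$ that identifies the component of $H$ containing any
terminal separated at $u$. It asks only whether the terminal or its mate lies
in given cells of side at least $\lambda$.
\end{lemma}

\begin{proof}
We use the following observation. If a component meets a cell $C\subseteq Q$ of
side at least $\lambda$ inside $R$, and also leaves $C$, then $C$ is
$R$-crossed or split by $R$.

\emph{Midline cuts.} If anything is separated, then $R$ is not heavy. The
program finds a midline $h$ between the terminal and its mate; $h$ has level
$\ell/2$. By~\eqref{eq:cell}, the answer is determined by $h$ and by the cell
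of side $\ell/(2k)$ containing the terminal. By the observation,
\eqref{eq:crossed} and~\eqref{eq:split}, only $O(\Lambda k)+\tO(k)$ such cells
occur, and the program tests them in turn.

\emph{Adaptive cuts.} Let $\tau$ be the largest power of two not exceeding
$\min\{M(R)/k,\ell/2\}$. We form \emph{groups} of joined components for $u$.
For each seam of $u$, the small components crossing it form a \emph{small
group}, with budget $\mu$. The \emph{big groups} of $u$, each with budget
$\tau$, are:
\begin{enumerate}[(1)]
\item the sets given by (v) at each adaptive node in the window of $u$;
\item for each midline cut of a non-heavy region $R'$ in the window, and each
port of $R'$ on a midline, the components crossing the fine edge of that port;
\item for each side of $Q^+$, the components that cross its line and meet $Q$.
\end{enumerate}
The groups in (2) and (3) are joined by~\eqref{eq:cell}. A port on a midline
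weighs half the side of the cell being cut, so each cut in (2) gives at most
$2\Lambda$ groups. Thus $u$ has $\tO(1)$ big groups, and its budgets sum to
$\tO(k\mu+\tau)=\tO(M(R)/k)$. Apply Lemma~\ref{lem:link}(a) once, to the groups
of all adaptive nodes together. By~\eqref{eq:total} the expected cost is
$\tO(\OPT/k)$.

Let $K$ be the component of a terminal separated at $u$. We claim that $K$ is
in a big group of $u$ or in a small group of a node in the window of $u$. If
$K\not\subseteq Q^+$, it is in a group of type (3). Otherwise, let $u'$ be the
last node of the window whose region contains $K$. Then $K$ lies in no single
part of the cut at $u'$. If that is a midline cut, $K$ is in a group of type
(2). If it is adaptive and $K$ is large there, $K$ is in a group of type (1).
If $K$ is small there, it crosses a seam of $u'$ by (iii). This proves the
claim.

For each small group of a node in the window, \emph{list} the cells that it
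meets and whose side equals its budget. There are $O(1)$ of them, since the
length of the seam and the diameters of the components are at most that budget.
For each big group of $u$, list the cells of side $\tau$ that contain a
terminal of the group separated at $u$. If such a cell also contains the mate,
the cut at $u$ splits it. Otherwise the observation applies. By (ii),
\eqref{eq:crossed} and~\eqref{eq:split}, there are $\tO(k)$ such cells. So the
whole list has $\tO(k)$ entries.

Given $t$, the program finds a smallest listed cell $C$ containing $t$, and
answers with the group for which $C$ was listed. That group meets $C$ and has
budget $\side(C)$. By the claim, some group containing the component of $t$
lists a cell containing $t$, so its budget is at least $\side(C)$, and it also
meets $C$. The two groups were therefore connected by Lemma~\ref{lem:link}(a).
\end{proof}

We can now describe the labelling for a node $v=(Q,R)$. By (ii), every part of
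every cut in the window is a union of $\tO(k)$ cells. So a program of size
$\tO(k)$ decides whether a terminal $t$ of $Q$ is in $R$. Suppose it is active.
If its mate is outside $Q^+$, the line through some side of $Q^+$ separates
them. By~\eqref{eq:cell}, all components that cross this line and meet $Q$ are
joined, so the line determines the label. If the mate is in $Q^+$, then $t$ is
separated at a node $u$ of the window. The program finds $u$ by testing the
mate against the successive cuts, and then runs the program of
Lemma~\ref{lem:rule} for $u$.

For points known to lie in $Q^+$, a question about a cell not contained in
$Q^+$ has a fixed answer and can be dropped. So we have a program labelling of
size $\tO(k)$. None of these bounds depends on $r$, so $r=k\log^ck$ suffices
for a large constant $c$. This proves part~(b), given the Cut Lemma.

\subsection{Proof of the Cut Lemma}\label{sec:cut}

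We use two known results.
\begin{itemize}
\item (\emph{Low-diameter partitions}~\cite{Bartal96}.) For every $N$-point
metric and $\Delta>0$, there is a random partition into sets of diameter at
most $\Delta$ that separates any two points $x,y$ with probability
$O(\log N)\,\dist(x,y)/\Delta$.
\item (\emph{Cycle separators}~\cite{Miller86}.) Every $N$-vertex plane
triangulation with nonnegative vertex weights has a simple cycle of
$O(\sqrt N)$ vertices with at most $2/3$ of the weight strictly on each side.
\end{itemize}

\subsubsection*{A metric that measures the cost of merging}

Subdivide $Q$, and then keep subdividing every $R$-crossed cell that is not
fine. Call the resulting tree $\cT$. By~\eqref{eq:crossed}, the sides of its
cells sum to $O(M)$. Its $R$-crossed leaves are fine. In particular, if a
crossing between two fine cells of $R$ lies between two leaves, then both
leaves are fine; we call them a \emph{crossed pair}. Let $\cK$ be the set of
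large components that lie in $R$ but in no single leaf. Every leaf met by a
member of $\cK$ is $R$-crossed, and hence fine.

Define a graph $\Gamma$ on the cells of $\cT$. Each cell is joined to its
parent by an edge whose length is the side of the cell. Two leaves met by the
same member of $\cK$ are joined by an edge of length zero. Then:
\begin{equation}\label{eq:realize}
\parbox{0.85\textwidth}{the anchors of two cells at distance $p$ in $\Gamma$
can be connected in $H$ at cost $O(p+\lambda)$.}
\end{equation}
Indeed, follow a shortest path, and add the anchor-tree edges that correspond
to its edges of positive length. The components along a maximal run of
zero-length edges are already joined, by~\eqref{eq:premerge}. Attaching them to
the anchors of the fine cells at the two ends of the run costs $O(\lambda)$,
and there are at most $1+p/\lambda$ runs.

\subsubsection*{Colours, tiles and walls}

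Let $\mathcal E$ consist of the parent--child pairs of $\cT$ and the crossed
pairs. The distance of a crossed pair in $\Gamma$ is at most a constant times
the weight of its ports. So the distances of all pairs in $\mathcal E$ sum to
$O(M)$.

Put $J=\log k$. For $j=0,\dots,J$, take a low-diameter partition of $\Gamma$
with $\Delta=M/(k2^j)$, identifying cells at distance zero, that separates at
most the expected number of pairs in $\mathcal E$. Let $\chi_j$ be the common
refinement of the partitions with indices up to $j$, viewed as a colouring.
Then $\chi_{j+1}$ refines $\chi_j$, each colour class of $\chi_j$ has diameter
at most $M/(k2^j)$, and $\chi_j$ separates $\tO(k2^j)$ pairs of $\mathcal E$.

Let $\cT_j$ be the smallest subtree of $\cT$, closed under parents and
siblings, that contains the children of $Q$ and both cells of every pair of
$\mathcal E$ separated by $\chi_j$. In $\cT_J$ we also include all cells of
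$\cT$ of side at least $\mu$; there are $O(k^2)$ of them by~\eqref{eq:crossed}.
Then $\cT_0\subseteq\dots\subseteq\cT_J$ and $|\cT_j|=\tO(k2^j)$. The leaves of
$\cT_j$ are the \emph{$j$-tiles}. All descendants in $\cT$ of a $j$-tile have
the same $\chi_j$-colour as the tile. A $J$-tile of side greater than $\mu$ is
a leaf of $\cT$ and is not fine, so it is not $R$-crossed.

Two $j$-tiles are \emph{adjacent} if they share a segment, which is then a side
of the smaller one. This segment is a \emph{$j$-wall} if the tiles have
different $\chi_j$-colours. There are $O(|\cT_j|)$ $j$-walls, and each is a
union of $(j+1)$-walls. Moreover:
\begin{equation}\label{eq:wall}
\parbox{0.85\textwidth}{if a wall contains a crossing between two fine cells of
$R$, then the wall is a fine edge and the crossing is not on a member of
$\cK$.}
\end{equation}
For if this happens on a $j$-wall, the two fine cells form a crossed pair
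separated by $\chi_j$. So they are $j$-tiles, and their distance in $\Gamma$ is
positive.

\subsubsection*{A plane graph in which changing colour is expensive}

Take disjoint closed intervals $I_0<I_1<\dots<I_J$ in $(0,\lambda/10)$, and
choose $w_j=k/2^j$ \emph{offsets} in $I_j$. For each colour of $\chi_j$, let
$U$ be the union of the $j$-tiles of that colour. For each offset $y\in I_j$,
draw the set of points of $U$ at $\ell_\infty$-distance exactly $y$ from the
complement of $U$. This set, a \emph{$j$-ring}, is a union of disjoint closed
polygons, and we make their corners vertices. Distinct rings are disjoint,
because the colourings are nested and the offsets increase with $j$.

On each side of each $j$-wall, along its perpendicular bisector, draw a
\emph{rung}. This is the path that joins the $w_j$ $j$-rings running beside the
wall, with one vertex on each. Its \emph{near} end is the one closest to the
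wall, and its \emph{far} end is the other. Put a vertex at the centre of every
$J$-tile, and add the following edges.
\begin{itemize}
\item Join the centres of adjacent $J$-tiles of the same $\chi_J$-colour,
through the midpoint of their common segment.
\item Join the far end of each rung of a $J$-wall to the centre of the $J$-tile
containing it.
\item If a $j$-wall lies in a $(j-1)$-wall, then on each side join the near end
of its rung to the far end of the rung of that $(j-1)$-wall. For any other
wall, join the near ends of its two rungs to each other.
\end{itemize}
These edges cause no crossings. An edge from a $j$-rung to a $(j-1)$-rung runs
beside the $(j-1)$-wall, away from its ends, in the empty strip between the
$(j-1)$-rings and the $j$-rings. All such edges in one strip fan in to a common
endpoint. The other edges come within $\lambda/10$ of the boundary of a
$J$-tile only next to the midpoint of the segment that they serve.

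We obtain a simple plane graph with
$O(|\cT_J|+\sum_jw_j|\cT_j|)=\tO(k^2)$ vertices. By construction, the centres
of any two adjacent $J$-tiles are connected by a path whose inner vertices all
lie on rungs of walls containing their common segment.

\subsubsection*{The cut}

Give the centre of each $J$-tile $C$ the weight $M(C\cap R)$, and give all
other vertices weight zero. Triangulate the graph and take a cycle separator
$\gamma$, which has $\tO(k)$ vertices. Let $A_1$ and $A_2$ be the unions of the
$J$-tiles whose centres are inside and outside $\gamma$. Let $S$ be the set of
$J$-tiles whose centres are on $\gamma$, and let $S_i$ be the union of those in
the $i$th child of $Q$. This gives (i).

Call a wall \emph{marked} if $\gamma$ has a vertex on one of its rungs. Suppose
two adjacent $J$-tiles are in different parts and neither is in $S$. Then
$\gamma$ meets the path between their centres, so their common segment is in a
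marked wall. Hence the boundaries between the parts are covered by the marked
walls and the sides of the tiles in $S$. These are $\tO(k)$ segments, each a
side of a cell of side at least $\lambda$. A split cell has one of them passing
through its interior, so it is an ancestor of the corresponding cell. This
gives (ii).

The seams are the sides of those tiles in $S$ that have side at most $\mu$,
together with the marked walls that are fine edges. A crossing as in (iii) is
on a marked wall or on the boundary of a tile in $S$. In the first case the
wall is a fine edge, by~\eqref{eq:wall}. In the second the tile is $R$-crossed,
so its side is at most $\mu$. This gives (iii).

\subsubsection*{Patching the seams}

Consider a seam of length $\nu$. Its line has level at least $\lambda$. By
Section~\ref{sec:patch}, the vertices $x^-$ of its crossings that share a cell
of side $\lambda/k$ are already connected by added edges. Choose one such
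vertex from each of these cells, and attach them all to the anchor of the cell
of side $\nu$ containing them. The attachments use length $O(\nu)$ in total
below scale $\lambda/k$, and $O(\nu)$ at each of the $O(\log k)$ scales above
it. Do the same for the vertices $x^+$, and cancel all but one of the surviving
crossings on the seam. This gives (iv), at total cost $\tO(k\mu)=\tO(M/k)$.

\subsubsection*{Merging the large components}

We claim that the tiles in $S$ have $\tO(2^j)$ different $\chi_j$-colours.
Suppose at least two colours occur. For each of them, $\gamma$ runs from the
centre of a tile of that colour to the centre of a tile of another colour. It
therefore has a vertex on each of the $w_j$ $j$-rings of the first colour. So
the number of colours is at most $\tO(k)/w_j$, as claimed.

For each $j$ and each $\chi_j$-colour that occurs in $S$, choose a
representative tile in $S$. Using~\eqref{eq:realize}, connect the anchor of
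each tile in $S$ to that of its $\chi_J$-representative. For $j\ge1$, connect
the anchor of each $\chi_j$-representative to that of its
$\chi_{j-1}$-representative. Since $\lambda\le M/k^2$, the cost is
\[
\tO(k)\cdot\frac{M}{k^2}+\sum_{j=1}^J\tO(2^j)\cdot\frac{M}{k2^{j-1}}
=\tO(M/k).
\]
The anchors of the tiles in $S$ now form $\tO(1)$ connected sets, one for each
$\chi_0$-colour. Finally, for each seam that is a side of a tile $C\in S$ and
contains a crossing, attach one component crossing it to $a(C)$. This costs
$\tO(k\mu)$.

A component as in (v) belongs to $\cK$ and crosses from one part to another.
By~\eqref{eq:wall} it does not do so on a wall. So it crosses a seam that is a
side of a tile $C\in S$, and by (iv) it is connected to $a(C)$. This gives (v),
and completes the proofs of Lemma~\ref{lem:cut} and
Theorem~\ref{thm:structure}. \qed

\subsection{Proof of Theorems~\ref{thm:plane} and~\ref{thm:general}}

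By Theorems~\ref{thm:structure} and~\ref{thm:correct}, the expected excess of
the output over the optimum, including the error from discretization, is
$O(\OPT/k)$ with pointer labellings and $\tO(\OPT/k)$ with program labellings.
Choose $k=O(1/\epsilon)$ in the first case and
$k=\epsilon^{-1}\log^{O(1)}(1/\epsilon)$ in the second, so that the expected
excess is at most $\epsilon\OPT/4$. Stop the algorithm if it exceeds four times
the expected running time found in Section~\ref{sec:time}. By Markov's
inequality, each of the two ways to fail has probability at most $1/4$. \qed

\section{Proof of the lower bound (Theorem~\ref{thm:lower})}

There are constants $\delta>0$ and $b_0$ for which 3SAT on $N_0$ clauses
reduces in polynomial time to the following \emph{gap problem} with
$N=N_0\polylog N_0$ \cite{Dinur07,PY91}. We are given a 3CNF formula $\varphi$
with $N$ clauses, in which each variable occurs at most $b_0$ times. We must
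decide whether $\varphi$ is satisfiable, or every assignment violates at least
$\delta N$ clauses. We prove the following unconditional statement.

\begin{theorem}\label{thm:reduction}
For $d\ge3$, a polynomial-time reduction maps $\varphi$ to a Steiner forest
instance in $\R^d$ and a number $T$. In the first case of the gap problem
$\OPT\le T$, and in the second $\OPT\ge(1+\Omega(N^{-1/d}))\,T$.
\end{theorem}

A scheme with running time $2^{O(\epsilon^{-\alpha d})}n^{O(1)}$ would then
solve the gap problem in time $2^{O(N^\alpha)}$, and Theorem~\ref{thm:lower}
follows. The idea is that two long neighbouring components can carry many bits
at once, one for each group of terminals that chooses between them.

\subsection{Route}

Let $q=\lceil(3N)^{1/d}\rceil$. A \emph{line} is an axis-parallel line of the
grid $[q]^d$. Every permutation of $[q]^d$ is a product of $2d-1$ permutations
that each move points only along the lines of one direction. This is the
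classical routing of Bene\v{s}~\cite{Benes65}. To prove it, form the
$q$-regular bipartite multigraph in which each point joins its source line to
its destination line in the first direction, and edge-colour it with $q$
colours. Move each point to the layer named by its colour, route within the
layers by induction, and finish with a move in the first direction.

Put the variables of $\varphi$ at distinct grid points, and likewise the
clauses. Assign each variable to a line through its point. The occurrences
decompose into $O(1)$ matchings between variables and clauses. So each
occurrence gets a route of $2d-1$ moves along lines, from its variable to its
clause, and every grid point is the end of $O(1)$ moves. For each move, create
a copy of the variable and assign it to the line of the move. At the start of
the move, place two 2-clauses that equate this copy with the preceding one, or
with the original variable. Rewrite each original clause using the last copies.

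In the resulting formula $\psi$, each clause is placed at a point common to the
lines of its variables, and each point holds $O(1)$ clauses. Each line is
involved in the routes of $O(q)$ original clauses.

\subsection{Encode as a graph}

The graph $G$ has a \emph{ground} vertex $g$, and a \emph{hub} for each of the
$m$ lines that carry a variable. A \emph{gadget} for a set of literals has one
\emph{literal vertex} for each of them, adjacent to $g$ and to the hub of its
variable. It also has a \emph{selector}, adjacent to these literal vertices
only.

Each clause of $\psi$ gets a gadget whose selector must be connected to $g$.
Each variable $y$ gets two gadgets for $\{y,\bar y\}$, whose selectors must be
connected to the hub of $y$; we place them with a clause containing $y$.
Finally, all vertices for the same literal must be connected to one another.
Let $p$ be the number of vertices, and let $\mathrm{opt}(G)$ be the least
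number of edges that meets these requirements.

\begin{lemma}\label{lem:graph}
In the first case of the gap problem, $\mathrm{opt}(G)\le p-m-1$. In the
second, $\mathrm{opt}(G)\ge p-m-1+\Omega(q^{d-1})$.
\end{lemma}

\begin{proof}
Given a satisfying assignment, join true literal vertices to $g$ and false ones
to their hubs. Join each clause selector to a true literal, and each variable
selector to the false one. This is a feasible forest with $m+1$ components.

Conversely, take a feasible spanning forest with $p-m-1+s$ edges, and hence
$m+1-s$ components. A component containing neither $g$ nor a hub would contain
no selector. It would be a single literal vertex, which is impossible because
each literal has at least two. So at most $s$ hubs are connected to $g$; call
their lines \emph{bad}.

Set a variable to true if its positive literal is connected to $g$. On a line
that is not bad, the variable gadgets force one of the two literals into the
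component of the hub. So on such a line, any literal connected to $g$ is true.
Every clause of $\psi$ has a literal connected to $g$, and is therefore
satisfied unless it has a variable on a bad line. It follows that all but
$O(sq)$ clauses of $\varphi$ are satisfied. In the second case, then,
$s=\Omega(N/q)=\Omega(q^{d-1})$.
\end{proof}

\subsection{Embed}

We represent each vertex of $G$ by a \emph{wire}, a connected union of unit
segments of the integer grid, so that:
\begin{itemize}
\item wires of adjacent vertices are at distance exactly $1$, and other pairs
of wires are at distance at least $10$;
\item no set of diameter less than $10$ meets three wires;
\item the total length of the wires is $W=O(q^d)$.
\end{itemize}
To do so, replace each point of $[q]^d$ by a box of constant size. The box
holds the $O(1)$ gadgets placed at that point. It also holds a part of the wire
of each hub whose line passes through the point, reaching fixed positions on
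two opposite facets, and a part of the ground wire, reaching fixed positions on
all facets. As $d\ge3$, this bounded-size graph can be drawn in the box without
crossings. Magnify the drawing by a constant. For each edge, extend one of its
two wires along the drawn edge until it is at distance $1$ from the other.

We simulate wires by closely spaced terminals, as in~\cite{Bartlmae26}. Place
terminals at spacing $\eta=W^{-4}$ along every wire, and require consecutive
ones to be connected. Represent each requirement of $G$ by a pair of terminals
on the corresponding wires.

\begin{lemma}\label{lem:embed}
$W+\mathrm{opt}(G)-O(1/W)\le\OPT\le W+\mathrm{opt}(G)$.
\end{lemma}

\begin{proof}
For the upper bound, take the wires and one unit segment for each edge used.
For the lower bound, let $F$ be optimal, so that $\leng(F)\le W+p\le2W$. Put
$\rho=W^{-2}$.

Trim each unit segment of a wire by $2\rho$ at both ends, and surround it by a
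cylinder of radius $\rho$. These $W$ cylinders are disjoint. Call an interval
between consecutive terminals in a cylinder \emph{broken} if $F$ misses a
cross-section through it. Between the missed cross-sections of two successive
broken intervals there is a terminal, which must be connected to the outside of
the cylinder. So $F$ has length at least $\rho$ between them, and there are at
most $W+2W/\rho$ broken intervals in all. Every other interval is covered by
the projection of $F$ to the axis. The length of $F$ within distance $\rho$ of
the wires is thus at least $W-4\rho W-\eta(W+2W/\rho)=W-O(1/W)$.

The rest of $F$ consists of trees. Let $Y$ be one of them, touching the
$\rho$-neighbourhoods of $t\ge2$ wires. If $t=2$ and the two vertices are
adjacent, then $\leng(Y)\ge1-2\rho$, and we select their edge in $G$. In all
other cases $\leng(Y)\ge2t$. This is clear for $t=2$. For $t\ge3$, a closed
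walk of length $2\,\leng(Y)$ around $Y$ visits the $t$ neighbourhoods in some
cyclic order. Any two consecutive legs have total length at least $8$, so
$4\,\leng(Y)\ge8t$. In these cases we select, for each of the $t$ vertices, a
path of at most two edges to $g$.

The selected edges are feasible for $G$. So the rest of $F$ has length at least
$(1-2\rho)\,\mathrm{opt}(G)=\mathrm{opt}(G)-O(1/W)$.
\end{proof}

Take $T=W+p-m-1=O(q^d)$. By Lemmas~\ref{lem:graph} and~\ref{lem:embed}, the two
cases of the gap problem give $\OPT\le T$ and
$\OPT\ge T+\Omega(q^{d-1})=(1+\Omega(1/q))\,T$. This proves
Theorem~\ref{thm:reduction}. \qed

\section{Conclusion}

Euclidean Steiner forest has an $O(n\log n)$-time approximation scheme in every
fixed dimension. Under the Satisfiability Hypothesis, the best power of
$1/\epsilon$ in the exponent of the running time is $1$ in the plane and $d$ in
dimension $d\ge3$. We have not removed the factor $\polylog(1/\epsilon)$ from
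the planar exponent, and we do not know whether time $2^{O(1/\epsilon)}n\log n$
is possible. It also remains open whether the schemes can be derandomized at no
cost in $n$, and whether they can be made to run in linear time with the floor
function, as was done for tours in~\cite{MZ24}.

\end{document}
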